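\documentclass[10pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{prob}[thm]{Problem}
\newtheorem{rem}[thm]{Remark}
\newtheorem{notn}[thm]{Notation}

\def\CC{{\mathbb C}}
\def\RR{{\mathbb R}}
\def\PP{{\mathbb P}}
\def\fraka{{\mathfrak a}}
\def\frakb{{\mathfrak b}}
\def\del{\partial}
\def\eps{\varepsilon}
\def\Pf{\operatorname{Pf}}
\def\sgn{\operatorname{sgn}}
\def\ideal#1{\langle #1\rangle}
\numberwithin{equation}{section}

\begin{document}

\title[Unstable lacunas]{Unstable lacunas and the Petrovsky condition
for strictly hyperbolic operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $a$ be a strictly hyperbolic form in $n$ variables. Petrovsky gave
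a topological condition that is sufficient for a region to be a lacuna
of the operator $a(D)$, and necessary for it to be a stable lacuna. We
show that stability cannot be omitted from this theorem. For every
$n\geq 6$ we construct a strictly hyperbolic form of degree five or
six with a lacuna that violates the Petrovsky condition and is
destroyed by arbitrarily small perturbations. For $n\geq 7$ the
fundamental solution vanishes on this lacuna.

The same region is a lacuna of $a^k$ exactly when
$k\le\lfloor n/2\rfloor-2$. The examples are singular along a complex
quadric without real points, and the periods that detect the Petrovsky
cycle need poles of higher order there.
\end{abstract}
\maketitle

\section{Introduction}

Let $a$ be a hyperbolic form of degree $m$ in $n$ variables. The
forward fundamental solution of $a(D)$ is supported in a convex cone,
and it is real analytic away from the wave front. On some components
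of the complement of the wave front it may vanish, or reduce to a
polynomial. Such components are called lacunas.

The basic example is the wave operator, with
$a=t^2-\xi_1^2-\cdots-\xi_{n-1}^2$. Inside the light cone its
fundamental solution is a multiple of
\[
\frac{(x_0^2-x_1^2-\cdots-x_{n-1}^2)^{1-n/2}}{\Gamma(2-n/2)},
\]
and so it vanishes there for even $n\geq 4$. This is Huygens'
principle.

In 1945, I.G.~Petrovsky \cite{Pet} explained lacunas of strictly
hyperbolic operators by topology. A point $x$ off the wave front
determines a projective hyperplane $X$, and a cycle of dimension $n-2$
in the complex variety $X\setminus\{a=0\}$. High derivatives of the
fundamental solution at $x$ are periods of this cycle. If the cycle is
homologous to zero (the {\em Petrovsky condition}), then $x$ lies in a
lacuna. Petrovsky proved the converse for {\em stable} lacunas, those
that survive all small changes of the coefficients.

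Atiyah, Bott and G{\aa}rding \cite{ABG1,ABG2} extended the theory to
all hyperbolic forms. Using algebraic de Rham cohomology \cite{Gro},
they showed that the Petrovsky condition holds precisely when the
region is a lacuna for every power $a^k$. The local theory is treated
in \cite{Vas}. With multiple real characteristics, the first power
alone does not suffice. For instance, G{\aa}rding's formulas
\cite{Gar} show that for the determinant of symmetric $4\times4$
matrices the positive cone is a lacuna of $a$ but not of $a^2$.

This leaves the question for the operators that Petrovsky considered:
{\em does every lacuna of a strictly hyperbolic operator satisfy the
Petrovsky condition, and is it therefore stable?} The answer is yes if
the complex projective hypersurface $a=0$ is smooth (see Remark
\ref{rem-smooth}). To our knowledge the general case has remained
open.

\bigskip

In this note we show that the answer is no for every $n\geq 6$. The
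precise statement is Theorem \ref{thm-main}. Its simplest instance is
the quintic (\ref{eqn-odd}) in seven variables, whose fundamental
solution vanishes in a conic neighborhood of the positive time axis.

The rest of this section collects the classical facts that we need. In
Section 2 we study forms that are singular along an imaginary quadric,
and reduce the theorem to two statements about periods. Section 3
proves them in odd dimension by stereographic projection. Section 4
proves them in even dimension by the global residue theorem. In
Section 5 we draw the conclusions and comment on the role of the
singularities.

\begin{notn}
We write $\xi=(t,\xi')\in\RR\times\RR^{n-1}$, with dual coordinates
$x=(x_0,\ldots,x_{n-1})$, and $D=-i\del_x$. The point
$x=(1,0,\ldots,0)$ on the time axis is denoted by $e$. For a real or
complex vector $v$, the symbol $|v|^2$ stands for the polynomial
$\sum v_j^2$. The area of the unit sphere $S^j$ is $|S^j|$.

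In one variable $s$ we use the distributions
\[
\Pf s^{-j}=\frac{(s-i0)^{-j}+(s+i0)^{-j}}{2},\qquad
\delta_j(s)=\frac{(s-i0)^{-j}-(s+i0)^{-j}}{2\pi i}.
\]
Thus $\delta_j=(-1)^{j-1}\delta^{(j-1)}/(j-1)!$. The meromorphic
family $|s|^\lambda s^{-j}$ is regular at $\lambda=0$, with value
$\Pf s^{-j}$ \cite[Ch.~I, \S3]{GS}.
\end{notn}

\subsection{Lacunas}\hfill

A real form $a$ of degree $m$ is {\em strictly hyperbolic} if for each
real $\xi'\neq0$ the polynomial $a(t,\xi')$ has $m$ distinct real
roots in $t$. This is an open condition on $a$. The sign
$\sigma=\sgn\del_ta$ is then locally constant near the nonzero real
zeros of $a$.

Put $u_\pm=\lim_{s\downarrow0}a(t\mp is,\xi')^{-k}$. The inverse
Fourier transform of $u_\pm$ is a fundamental solution of $a(D)^k$
supported in $\pm x_0\geq0$. We write $E_k=E_k(a)$ for the one that
belongs to $u_+$. It is homogeneous of degree $mk-n$. Its support lies
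in the {\em propagation cone}, the dual of the cone on which $t$
exceeds all roots of $a(\cdot,\xi')$. It is real analytic outside the
{\em wave front}
\[
W(a)=\{s\,\sigma(\xi)\nabla a(\xi):\ s\geq0,\ 0\neq\xi\in\RR^n,\
a(\xi)=0\};
\]
see \cite{ABG1} or \cite[\S12.6]{Hor}.

\begin{df}
A component $L$ of $\RR^n\setminus W(a)$ is a {\em lacuna} of $a^k$ if
$E_k$ is a polynomial on $L$. It is a {\em strong} lacuna if $E_k$
vanishes on $L$. A lacuna of $a$ is {\em stable} if each of its points
lies in a lacuna of every real form of degree $m$ sufficiently close
to $a$.
\end{df}

By homogeneity, every lacuna of $a^k$ is strong if $mk<n$. About the
Petrovsky condition we use only its sufficiency \cite{ABG1}: if it
holds at a point of $L$, then $L$ is a lacuna of $a^k$ for all
$k\geq1$.

\subsection{The Herglotz-Petrovsky formula}\hfill

Let $c(\xi')$ be a positive multiple of $a(0,\xi')$. By Euler's
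identity, $e\notin W(a)$ if and only if $\nabla c\neq0$ at all nonzero
real zeros of $c$. Assume that this is so.

\begin{df}
The {\em period} of a rational function $\phi=u/c^j\in\CC[\xi',1/c]$,
homogeneous of degree $1-n$, is
\[
I(\phi)=\int_{S^{n-2}}u\cdot
\left((c-i0\sigma)^{-j}-(-1)^n(c+i0\sigma)^{-j}\right).
\]
The integrand is $2u\Pf c^{-j}$ for odd $n$, and
$2\pi i\,\sigma u\,\delta_j(c)$ for even $n$.
\end{df}

Taking boundary values commutes with differentiation. Hence, by
Stokes' theorem, $I$ vanishes on all partial derivatives of
homogeneous elements of $\CC[\xi',1/c]$ of degree $2-n$. We also
recall that the integral over the unit sphere in $\RR^j$ of an
integrand of degree $-j$ may be computed on any other cross section of
the rays, using the Kronecker form.

We need the classical formula of Herglotz and Petrovsky only at the
point $e$, and recall its derivation.

\begin{lem}
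\label{lem-HP}
If $q=n-1-mk+|\alpha|\geq0$, then
\[
\del_x^\alpha E_k(e)=\kappa\cdot
I\left(\del_t^q(\xi^\alpha a^{-k})|_{t=0}\right),
\]
where $\kappa\neq0$ depends only on $n$, $q$ and $\alpha$.
\end{lem}

\begin{proof}
Put $v=\xi^\alpha(u_+-(-1)^nu_-)$. On $x_0>0$ the inverse Fourier
transform of $v$ is $D^\alpha E_k$. The distribution $v$ is
homogeneous of degree $q+1-n>-n$, so it is determined by its
restriction to the unit sphere, where $u_\pm=(a\mp i0\sigma)^{-k}$.
Since $u_+(-\xi)=(-1)^{mk}u_-(\xi)$, we have $v(-\xi)=(-1)^qv(\xi)$.
In polar coordinates, therefore,
\[
(2\pi)^nD^\alpha E_k(x)
=\frac12\int_{S^{n-1}}v(\omega)\int_\RR s^qe^{is\,x\cdot\omega}\,ds\,d\omega
=\pi(-i)^q\int_{S^{n-1}}v(\omega)\,\delta^{(q)}(x\cdot\omega)\,d\omega .
\]
For $x$ near $e$ the hyperplane $x\cdot\omega=0$ is transversal to the
real zeros of $a$, so the last integral is smooth in $x$. At $x=e$ its
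integrand has degree $-n$ and is supported on $t=0$. Computing it on
the cylinder $\RR\times S^{n-2}$ gives
$(-1)^q\int_{S^{n-2}}(\del_t^qv)|_{t=0}$, which proves the lemma.
\end{proof}

\section{Forms with an imaginary double locus}

From now on $n\geq6$. Put $d=2$ for even $n$ and $d=3$ for odd $n$,
and write
\[
\xi'=(z,\eta)\in\RR^d\times\RR^r,\qquad r=n-1-d=2\nu-1,\qquad
\nu=\lfloor n/2\rfloor-1\geq2 .
\]
The coordinate dual to $z_1$ is $x_1$.

\subsection{The double locus}\hfill

\begin{df}
Let
\begin{align*}
P&=|z|^2+t^2,\\
N&=(\eta_1-t)^2+\eta_2^2+\cdots+\eta_r^2,\\
Q_j&=|z|^2+|\eta|^2-\tfrac j3(\eta_1-t)^2\qquad(j=1,2),
\end{align*}
and consider the ideals
\[
\fraka=\ideal{P,\eta_1-t,\eta_2,\ldots,\eta_r}\subseteq\CC[\xi],\qquad
\frakb=\ideal{|z|^2,\eta_1,\ldots,\eta_r}\subseteq\CC[\xi'].
\]
\end{df}

The only real zero of $\fraka$ is the origin, and setting $t=0$ maps
$\fraka$ onto $\frakb$. One has $Q_j\in\fraka$ and $N\in\fraka^2$. The
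forms $Q_j(0,\xi')$ are positive definite. For real $\xi'\neq0$ the
roots of $Q_1Q_2$ are the four distinct nonzero real numbers
\begin{equation}
\label{eqn-roots}
t=\eta_1\pm\sqrt3\,|\xi'|,\qquad t=\eta_1\pm\sqrt{3/2}\,|\xi'|.
\end{equation}

Our examples will lie in $\fraka^2$. Then $a^{-k}$ has order at least
$-2k$ along the variety of $\fraka$. Differentiation in $t$ lowers
this order, but the loss can be recovered by adding derivatives in the
other variables.

\begin{lem}
\label{lem-order}
Let $a\in\fraka^2$ be a form with $a(0,\xi')\not\equiv0$, let $u$ be
any form, and let $\zeta$ be one of the variables $z_1,z_2$. For
$k\geq1$ and $q\geq0$ one can write
\[
\del_t^q(ua^{-k})|_{t=0}=\phi_0+\del_{\eta_1}\phi_1+\del_\zeta\phi_2
\]
with homogeneous $\phi_0,\phi_1,\phi_2\in\CC[\xi',1/(\zeta c)]$, all
three summands being of the same degree, such that $\phi_0$ is a sum
of terms
\[
\frac{U}{\zeta^hc^j},\qquad j\geq k,\quad U\in\frakb^{2(j-k)}.
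\]
\end{lem}

\begin{proof}
The vector field $V=\del_t+\del_{\eta_1}-(t/\zeta)\del_\zeta$ kills
the given generators of $\fraka$. It therefore preserves all powers of
$\fraka\cdot\CC[\xi,1/\zeta]$. Since $a\in\fraka^2$, it also preserves
\[
M=\sum_{j\geq k}\fraka^{2(j-k)}\,\CC[\xi,1/\zeta]\,a^{-j}.
\]
The same then holds for the operator
\[
V'\phi=V\phi+\frac{t}{\zeta^2}\phi
=\del_t\phi+\del_{\eta_1}\phi-\del_\zeta\left(\frac{t\phi}{\zeta}\right),
\]
which is homogeneous of degree $-1$. By induction on $q$, the
difference $\del_t^q\phi-(V')^q\phi$ lies in the sum of the images of
$\del_{\eta_1}$ and $\del_\zeta$ on $\CC[\xi,1/(\zeta a)]$. Take
$\phi=ua^{-k}\in M$ and set $t=0$.
\end{proof}

\subsection{A criterion for instability}\hfill

\begin{prop}
\label{prop-criterion}
Let $a$ be strictly hyperbolic of degree $m$, where $d+2\le m\le n$,
and suppose that $e\notin W(a)$. Let $L$ be the component of
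$\RR^n\setminus W(a)$ containing $e$. Assume:
\begin{enumerate}
\item[(A)] $I\left(\del_t^q(ua^{-k})|_{t=0}\right)=0$ whenever
$1\le k<\nu$, $q\geq0$, and $u$ is a form of degree $mk+q+1-n$;
\item[(B)] $I\left(z_1^{m\nu-n+1}/c^\nu\right)\neq0$.
\end{enumerate}
Then $L$ is a lacuna of $a^k$ if and only if $k<\nu$. Moreover, for
all sufficiently small real $\lambda\neq0$ the form
\[
a_\lambda=a+\lambda t^2z_1^{m-2}
\]
is strictly hyperbolic, $e\notin W(a_\lambda)$, and $e$ lies in no
lacuna of $a_\lambda$.
\end{prop}

\begin{proof}
Let $k<\nu$. By (A) and Lemma \ref{lem-HP}, all derivatives of $E_k$
of order greater than $mk-n$ vanish at $e$. As $E_k$ is analytic on
the connected set $L$, it is a polynomial there.

By (B) and Lemma \ref{lem-HP} with $q=0$, a derivative of $E_\nu$ of
order $m\nu-n+1$ is nonzero at $e$. Since $E_\nu$ is homogeneous of
degree $m\nu-n$, it is not a polynomial on $L$. The relation
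$a(D)E_{k+1}=E_k$ gives the same conclusion for all $k\geq\nu$.

For small $\lambda$ the form $a_\lambda$ is strictly hyperbolic. It
agrees with $a$ to first order along $t=0$. So $e\notin W(a_\lambda)$,
and both forms define the same functional $I$. Put $l=m-d-1\geq1$. For
the derivative $\del_{x_1}^lE_1(a_\lambda)$, the integer $q$ of Lemma
\ref{lem-HP} is $2\nu-2$. Modulo $t^{2\nu}$,
\[
\frac{z_1^l}{a_\lambda}\equiv\sum_{j=0}^{\nu-1}(-\lambda)^j\,
\frac{t^{2j}z_1^{l+(m-2)j}}{a^{j+1}} .
\]
The terms with $j<\nu-1$ contribute nothing, by (A). In the last term
all $q$ derivatives must fall on $t^{2\nu-2}$. As
$l+(m-2)(\nu-1)=m\nu-n+1$, we obtain
\[
\del_{x_1}^lE_1(a_\lambda)(e)=\kappa\,(2\nu-2)!\,(-\lambda)^{\nu-1}\,
I\left(\frac{z_1^{m\nu-n+1}}{a(0,\xi')^\nu}\right).
\]
This is nonzero by (B). But $E_1(a_\lambda)$ has degree $m-n\le0$, so
it is constant on any lacuna.
\end{proof}

\section{A quintic in odd dimension}

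In this section $n\geq7$ is odd, so that $z\in\RR^3$. We set
\begin{equation}
\label{eqn-odd}
a=t\,Q_1Q_2+\eps\,z_1\left((P+N)^2-16z_1^2N\right)\in\fraka^2 .
\end{equation}
By (\ref{eqn-roots}) the form $tQ_1Q_2$ is strictly hyperbolic. Hence
so is $a$ for small $\eps>0$. We take
\[
c=z_1\Delta,\qquad \Delta=(|z|^2+|\eta|^2)^2-16z_1^2|\eta|^2 .
\]
For real $\xi'\neq0$ one has $\Delta>0$ if $z_1=0$ or $\eta=0$. For
fixed real $\eta\neq0$, the form $\Delta$ vanishes simply on the two
disjoint spheres with centers $(\pm2|\eta|,0,0)$ and radius
$\sqrt3\,|\eta|$. It follows that $e\notin W(a)$.

\subsection{Vanishing periods}\hfill

Under stereographic projection, the two spheres and the plane $z_1=0$
become three parallel sections of $S^3$. This reduces the periods to
integrals in one variable.

\begin{lem}
\label{lem-odd-vanish}
Let $\phi=U/(z_1^h\Delta^j)$ be homogeneous of degree $-3-r$, where
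$U\in\frakb^\ell$ and $\ell\geq2j-r$. Then $I(\phi)=0$.
\end{lem}

\begin{proof}
Averaging $U$ over the orthogonal group of $\eta$ does not change
$I(\phi)$. So we may assume that $U=|z|^{2b}z^\beta|\eta|^f$, with $f$
even and $b+f\geq\ell$. Comparing degrees gives
$2b+|\beta|+f=h+4j-3-r$, and hence
\begin{equation}
\label{eqn-degree}
b+|\beta|\le h+2j-3 .
\end{equation}

Let $w=2|\eta|z_1\Delta/(|z|^2+|\eta|^2)^3$, a function of degree
zero. For $\operatorname{Re}\lambda\gg0$,
\begin{equation}
\label{eqn-regularize}
\int_{S^{n-2}}\phi\,|w|^\lambda
=|S^{r-1}|\int_{\RR^3}\left(\phi\,|w|^\lambda\right)\big|_{|\eta|=1}\,dz .
\end{equation}
The meromorphic continuation of the left side is regular at
$\lambda=0$, with value $I(\phi)/2$. Away from $\eta=0$ this holds
because $w$ is a unit times $c$. Near $\eta=0$ the integrand is a
smooth function times $|\eta|^\lambda\cdot|z_1|^\lambda z_1^{-h}$.
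Where both of these factors are singular, $\eta$ and $z_1$ are part of
a coordinate system on the sphere, and so the assertion holds there as
well.

On the right side put $R=1+|z|^2$ and $Z=(2z,|z|^2-1)/R\in S^3$. Then
$1/R$, $|z|^2/R$ and the entries of $z/R$ are affine functions of $Z$,
and
\[
z_1=RZ_1/2,\quad \Delta=R^2(1-4Z_1^2),\quad w=Z_1(1-4Z_1^2),\quad
dz=(R/2)^3\,dZ .
\]
Up to a constant, therefore,
\[
\phi\,dz=\frac{H(Z)\,dZ}{Z_1^h(1-4Z_1^2)^j},\qquad
H=\frac{|z|^{2b}z^\beta}{R^{h+2j-3}} .
\]
By (\ref{eqn-degree}), $H$ is a polynomial in $Z$ of degree at most
$h+2j-3$. Its mean over the section $Z_1=s$ is a polynomial in $s$
with the same degree bound. The measure $dZ$ projects to
$4\pi\sqrt{1-s^2}\,ds$. So the value of (\ref{eqn-regularize}) at
$\lambda=0$ has the form
\[
\Pf\int_{-1}^1\psi(s)\sqrt{1-s^2}\,ds,
\]
where $\psi$ is rational, has poles only at $0$ and $\pm1/2$, and is
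$O(s^{-3})$ at infinity. This is a constant multiple of the integral
of $\psi(s)\sqrt{s^2-1}\,ds$ over a contour surrounding $[-1,1]$. That
integral vanishes, since $\psi(s)\sqrt{s^2-1}$ is holomorphic outside
$[-1,1]$ and is $O(s^{-2})$.
\end{proof}

\subsection{A nonzero period}\hfill

\begin{lem}
\label{lem-odd-nonzero}
For $\mu>1$,
\[
\Pf\int_{\RR^3}\frac{dz}{(1+|z|^2)^2-4\mu z_1^2}=\frac{\pi^3}{2\sqrt\mu}.
\]
\end{lem}

\begin{proof}
The denominator vanishes simply on two disjoint spheres that avoid the
origin. We may thus add $i\tau|z|^2$ to it, take the real part of the
integral, and let $\tau\downarrow0$. Write $z=s\omega$ with
$\omega\in S^2$, and put $A=4-4\mu\omega_1^2+i\tau$. The radial
integral is
\[
\int_0^\infty\frac{ds}{(s-1/s)^2+A}
=\frac12\int_0^\infty\frac{d(s-1/s)}{(s-1/s)^2+A}=\frac{\pi}{2\sqrt A},
\]
where the first equality uses the substitution $s\mapsto1/s$. By
dominated convergence, the required limit is
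\[
\frac{\pi^2}{2}\int_{\mu\omega_1^2<1}
\frac{d\omega_1}{\sqrt{1-\mu\omega_1^2}}=\frac{\pi^3}{2\sqrt\mu}.
\qedhere
\]
\end{proof}

\begin{prop}
\label{prop-odd}
For small $\eps>0$ the form (\ref{eqn-odd}) satisfies the hypotheses
of Proposition \ref{prop-criterion}.
\end{prop}

\begin{proof}
For (A), apply Lemma \ref{lem-order} with $\zeta=z_1$. As $z_1$
divides $c$, both $\phi_1$ and $\phi_2$ lie in $\CC[\xi',1/c]$, and
their derivatives have period zero. If $k<\nu$, then
$2(j-k)\geq2j-r$. Hence $I(\phi_0)=0$ by Lemma \ref{lem-odd-vanish}.

For (B), note that $z_1^{5\nu-n+1}/c^\nu=z_1^{2\nu-2}/\Delta^\nu$.
This function is smooth on the sphere near $\eta=0$, and its period is
\[
2\,|S^{r-1}|\cdot\Pf\int_{\RR^3}
\frac{z_1^{2\nu-2}\,dz}{\left((1+|z|^2)^2-16z_1^2\right)^\nu}.
\]
Differentiating the formula of Lemma \ref{lem-odd-nonzero} $\nu-1$
times at $\mu=4$ shows that this is nonzero.
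\end{proof}

\section{A sextic in even dimension}

Now let $n\geq6$ be even, so that $z\in\RR^2$. The period depends in
this case on the sign $\sigma$, which we must control. Put
\begin{align*}
C&=z_2^2(P-2N)^2+N(z_1^2-N)^2-\gamma(P+N)^3,\\
B&=z_1(P^2-5z_2^2N),
\end{align*}
and
\begin{equation}
\label{eqn-even}
a=\eps^2C+\eps\,tB-t^2Q_1Q_2\in\fraka^2 .
\end{equation}
We first choose $\gamma>0$ small, and then $\eps>0$ small. Let $c$ and
$b$ be the restrictions of $C$ and $B$ to $t=0$.

\subsection{Two plane cubics}\hfill

In the chart $z_1=1$, with $y=z_2$ and $\rho^2=|\eta|^2$, we have
$c=A_1^2+A_2^2-\gamma g$, where
\[
A_1=y(1+y^2-2\rho^2),\qquad A_2=\rho(1-\rho^2),\qquad
g=(1+y^2+\rho^2)^3 .
\]
The cubics $A_1$ and $A_2$ have no common zero at infinity, and nine
common zeros in $\CC^2$. Their Jacobian
$J=(1+3y^2-2\rho^2)(1-3\rho^2)$ and the function $b$ take the
following values there:
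\begin{equation}
\label{eqn-table}
\begin{array}{c|cccc}
(y,\rho)&(0,0)&(0,\pm1)&(\pm1,\pm1)&(\pm i,0)\\ \hline
\text{number of points}&1&2&4&2\\
J&1&2&-4&-2\\
b&1&1&-1&0
\end{array}
\end{equation}
At the seven real points, $b$ and $J$ have the same sign. We call the
two imaginary points $o_\pm=(\pm i,0)$.

Let $o$ be one of the real points. By the Morse lemma with parameters
there are real analytic coordinates $A_1',A_2'$ near $o$, depending
analytically on $\gamma$ and equal to $A_1,A_2$ for $\gamma=0$, such
that
\begin{equation}
\label{eqn-morse}
c=(A_1')^2+(A_2')^2-h,\qquad h=\gamma g(o)+O(\gamma^2)>0 .
\end{equation}
For small $\gamma$ the real plane curve $c=0$ hence consists of seven
small ovals, and $\nabla c\neq0$ on them.

\begin{lem}
\label{lem-even-hyperbolic}
The form (\ref{eqn-even}) is strictly hyperbolic and $e\notin W(a)$.
All nonzero real zeros of $c$ have $z_1\neq0$. In the chart $z_1=1$,
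the sign $\sigma$ over the oval around $o$ is $\sgn J(o)$.
\end{lem}

\begin{proof}
For $\gamma=0$ we have $c\geq0$ on $S^{n-2}$, and $z_1b\neq0$ at the
zeros of $c$. So for small $\gamma$ we still have $z_1b\neq0$ at the
zeros of $c$, and $b^2+4c\,(Q_1Q_2)(0,\xi')>0$ on all of $S^{n-2}$.

For $\xi'\in S^{n-2}$ and small $\eps$, the form $a$ has four simple
real roots near those in (\ref{eqn-roots}). It has two more near $0$,
because
\[
\eps^{-2}a(\eps\tau,\xi')=c+\tau b-\tau^2(Q_1Q_2)(0,\xi')+O(\eps)
\]
and the quadratic on the right has positive discriminant. These
statements are uniform in $\xi'$, so $a$ is strictly hyperbolic.

At a real zero of $c$ with $\eta\neq0$, the gradient of $c$ is nonzero
by (\ref{eqn-morse}). If $\eta=0$, then $\del_\rho c=0$ by symmetry,
so $\del_yc\neq0$. Thus $e\notin W(a)$. Finally,
$\del_ta(0,\xi')=\eps b+O(\eps^2)$, and the last claim follows from
(\ref{eqn-table}).
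\end{proof}

\subsection{Moving the period to the imaginary points}\hfill

The functions $w_\pm=A_1\pm iA_2$ are local coordinates at each of the
nine points $o$, and $c=w_+w_--\gamma g$. Let $T_o$ be the torus
$|w_+|=|w_-|=R$ near $o$, oriented by $d\arg w_+\wedge d\arg w_-$. The
radius $R$ is small and is fixed before $\gamma$, so we may assume
that $|\gamma g|\le R^2/2$ on all nine tori. Since $g$ vanishes to
third order at $o_\pm$, we may assume that on these two tori the
inequality persists as $R$ decreases to $0$.

For $\phi\in\CC[y,\eta,1/(yc)]$ define
\[
\Lambda_\pm(\phi)=\int_{T_{o_\pm}}\rho^{r-1}
\left(\int_{S^{r-1}}\phi(y,\rho\omega)\,d\omega\right)dy\wedge d\rho .
\]
This is the integral of $\phi\,dy\wedge d\eta$ over the cycle
$T_{o_\pm}\times S^{r-1}\to\CC^{1+r}$ given by
$(y,\rho,\omega)\mapsto(y,\rho\omega)$. Consequently $\Lambda_\pm$
vanishes on partial derivatives, and it does not change when $R$
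decreases.

\begin{lem}
\label{lem-residue}
If $\phi=u/c^j$ is homogeneous of degree $1-n$, with $u$ a polynomial,
then
\[
I(\phi)=\Lambda_+(\phi|_{z_1=1})+\Lambda_-(\phi|_{z_1=1}).
\]
\end{lem}

\begin{proof}
Put $v(y,\rho)=\rho^{r-1}\int_{S^{r-1}}u(1,y,\rho\omega)\,d\omega$.
Since $u$ has degree $6j-r-2$ and $r$ is odd, $v$ is a polynomial of
degree at most $6j-3$, and it is even in $\rho$. The integrand of
$I(\phi)$ is even in $\xi'$ and supported in $z_1\neq0$. So $I(\phi)$
is twice the integral over the chart $z_1=1$, and polar coordinates in
$\eta$ give
\begin{equation}
\label{eqn-plane}
I(\phi)=2\pi i\int_{\RR^2}\sigma v\,\delta_j(c)\,dy\,d\rho .
\end{equation}

Let $\Omega=v\,dy\wedge d\rho/c^j$. We claim that the oval around a
real point $o$ contributes $-\int_{T_o}\Omega$ to (\ref{eqn-plane}).
In the coordinates (\ref{eqn-morse}) put $w'_\pm=A_1'\pm iA_2'$. For
small $\gamma$, the torus $T_o$ is homotopic within $c\neq0$ to the
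torus $|w'_\pm|=R$. For $H$ holomorphic near the closed polydisc
$|w'_\pm|\le R$ one has
\[
\int H\,\delta_j(c)\,dA_1'\,dA_2'
=\frac{\pi}{(2\pi i)^2}\int_{|w_\pm'|=R}
\frac{H\,dw_+'\wedge dw_-'}{(w_+'w_-'-h)^j}.
\]
Indeed, for $H=(w_+')^l(w_-')^{l'}$ both sides vanish if $l\neq l'$,
and both equal $\pi\binom{l}{j-1}h^{l-j+1}$ if $l=l'$. Now take for
$H$ the quotient of $v$ by the Jacobian of $(A_1',A_2')$. This
Jacobian has sign $\sigma$ by Lemma \ref{lem-even-hyperbolic}, and
$dw_+'\wedge dw_-'=-2i\,dA_1'\wedge dA_2'$. The claim follows.

It remains to show that the integrals of $\Omega$ over all nine tori
add up to zero. On the tori, $\Omega$ is the sum of the uniformly
convergent series
\[
\sum_{l\geq0}\binom{j+l-1}{l}\gamma^l\,
\frac{vg^l\,dy\wedge d\rho}{w_+^{j+l}\,w_-^{j+l}} .
\]
As $\deg(vg^l)\le6(j+l)-3$, each term extends to $\PP^2$ without a
pole along the line at infinity. By the global residue theorem
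\cite[Ch.~5, \S1]{GH}, its residues at the nine common zeros of $w_+$
and $w_-$ have sum zero.
\end{proof}

\begin{prop}
\label{prop-even}
The form (\ref{eqn-even}) satisfies the hypotheses of Proposition
\ref{prop-criterion}.
\end{prop}

\begin{proof}
For (A), use Lemma \ref{lem-residue} and then Lemma \ref{lem-order}
with $\zeta=z_2$. The two derivative terms are killed by
$\Lambda_\pm$. On the cycles of radius $R$ the generators of $\frakb$
are $O(R)$, while $|c|\geq R^2/2$. So $\phi_0=O(R^{-2k})$ there, and
\[
\Lambda_\pm(\phi_0)=O(R^{r+1-2k})=O(R^{2\nu-2k}).
\]
Letting $R\to0$ gives $\Lambda_\pm(\phi_0)=0$ for $k<\nu$.

For (B) we compute $\Lambda_\pm(c^{-\nu})$. Since $J(o_\pm)=-2$, on
both tori we have
\[
\rho=\frac{w_+-w_-}{2i}+O(R^3),\qquad c=w_+w_-+O(R^3),
\]
and $dy\wedge d\rho=(1+O(R))\,dw_+\wedge dw_-/(4i)$. Letting $R\to0$
picks out the coefficient of $(w_+w_-)^{\nu-1}$ in
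$((w_+-w_-)/2i)^{2\nu-2}$. Hence
\[
\Lambda_+(c^{-\nu})=\Lambda_-(c^{-\nu})
=|S^{r-1}|\,\frac{(2\pi i)^2}{4^\nu\,i}\binom{2\nu-2}{\nu-1}\neq0,
\]
and (B) follows from Lemma \ref{lem-residue}.
\end{proof}

\section{Conclusions and remarks}

\subsection{The unstable lacunas}\hfill

\begin{thm}
\label{thm-main}
For every $n\geq6$ there is a strictly hyperbolic form $a$ in $n$
variables, of degree $5$ for odd $n$ and of degree $6$ for even $n$,
with the following properties. The point $e$ is interior to the
propagation cone and lies off the wave front. If $L$ is the component
of $\RR^n\setminus W(a)$ containing $e$, then:
\begin{enumerate}
\item $L$ is a lacuna of $a$, and it is a strong lacuna if $n\geq7$;
\item $L$ is a lacuna of $a^k$ if and only if
$k\le\lfloor n/2\rfloor-2$;
\item the Petrovsky condition fails at every point of $L$;
\item $L$ is not stable.
\end{enumerate}
\end{thm}

\begin{proof}
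Take the form (\ref{eqn-odd}) or (\ref{eqn-even}). For $|\xi'|=1$ its
largest root is close to $\eta_1+\sqrt3$, and hence positive. So $e$
is interior to the propagation cone. Statements (2) and (4) follow
from Propositions \ref{prop-criterion}, \ref{prop-odd} and
\ref{prop-even}. Statement (1) is the case $k=1$ of (2), since $m<n$
for $n\geq7$. If the Petrovsky condition held at a point of $L$, then
$L$ would be a lacuna of every power of $a$, contrary to (2).
\end{proof}

In particular, no power that is fixed in advance can replace all
powers in the theorem of Atiyah, Bott and G{\aa}rding, even for
strictly hyperbolic operators of fixed order.

\begin{cor}
For every $k\geq1$ there is a strictly hyperbolic quintic $a$ in
$2k+5$ variables with a common lacuna of $a,a^2,\ldots,a^k$ that is
not a lacuna of $a^{k+1}$.\qed
\end{cor}

\subsection{The role of the singularities}\hfill

\begin{rem}
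\label{rem-smooth}
Complex singularities are unavoidable in such examples. The Fourier
transform of the identity $\del_j(a^{-k})=-k(\del_ja)a^{-k-1}$ says
that $(\del_ja)(D)E_{k+1}$ is a constant multiple of $x_jE_k$. If the
projective hypersurface $a=0$ is smooth, then the Jacobian ideal
contains all monomials of large degree. So if $E_k$ is a polynomial on
$L$, all high derivatives of $E_{k+1}$ are polynomials there, and
hence so is $E_{k+1}$. Every lacuna of $a$ is then a lacuna of all
powers, and it satisfies the Petrovsky condition by \cite{ABG2}.
\end{rem}

\begin{rem}
The threshold $\nu$ has a local meaning. Transversally to the variety
of $\fraka$, at a general point, our forms are nondegenerate quadratic
forms in $2\nu$ variables. The local Bernstein-Sato polynomial there
is $(s+1)(s+\nu)$. The lacuna thus disappears exactly when $-k$
reaches the smaller root, which is when $a^{-k}$ begins to generate,
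over the differential operators, all germs with poles along $a=0$.
\end{rem}

We have not treated $n\le5$, and we do not claim that the degrees in
Theorem \ref{thm-main} are minimal. Our construction uses two
quadratic factors $Q_1,Q_2$ in order to stay inside $\fraka^2$, so it
does not reach degrees three and four.

\begin{prob}
Is there a strictly hyperbolic form of degree three or four with a
lacuna that violates the Petrovsky condition?
\end{prob}

\end{document}
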